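\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{condition}[lemma]{Condition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\df}[1]{\textbf{\textit{#1}}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\title{Clairvoyant thresholds are sharp}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two random 0-1 sequences are compatible if zeros can be deleted from them so that their ones never coincide. A sequence is $M$-embeddable into another if it occurs there as a subsequence with gaps at most $M$. For independent sequences, both properties are known to have positive probability when the parameters are extreme. We treat the whole range of parameters. The compatibility problem has a sharp phase transition: above the critical density the probability of surviving $n$ steps decays exponentially, and below it this probability approaches its positive limit at a polynomial rate. A finite test recognizes every density below the critical one, and hence the critical density is computable. In the embedding problem, for every $M$, either the probability of $M$-embedding $n$ letters decays exponentially, or the whole sequence is $(M+1)$-embeddable with positive probability.
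\end{abstract}

\section{Introduction}

Let $X=(X(1),X(2),\dots)$ and $Y=(Y(1),Y(2),\dots)$ be independent random sequences over a finite alphabet of at least two letters. Within each sequence the letters are i.i.d., and every letter has positive probability. We study two of the three problems for the clairvoyant demon collected in~\cite{Grimmett09}.

The first comes from~\cite{GLR}. Call $Y$ \df{$M$-embeddable} into $X$ if there are integers $0=a_0<a_1<\cdots$ with $a_j-a_{j-1}\le M$ and $X(a_j)=Y(j)$. Let $\rho(M)$ be the probability of this, and $\rho_n(M)$ the probability that the first $n$ letters can be so embedded.

The second is Winkler's. Here the letters are 0 and 1, and both sequences have density $p\in(0,1)$ of ones. They are \df{compatible} if zeros can be deleted from them so that no position holds a 1 in both. Let $\psi(p)$ be the probability of this, and $\psi_n(p)$ the probability that collisions can be avoided for the first $n$ letters of $Y$. The function $\psi$ is nonincreasing; put $p_c=\sup\{p:\psi(p)>0\}$.

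G\'acs~\cite{Gacs04} proved $p_c>0$, and reports there the bound $p_c<1/2$ of Kesten and Winkler. For fair coins, G\'acs~\cite{Gacs12} and Basu and Sly~\cite{BasuSly} proved $\rho(M)>0$ for large $M$, while $\rho_n(2)$ decays exponentially~\cite{GLR}. The existence proofs work only far from the threshold: the one in~\cite{Gacs04} covers densities up to about $10^{-246}$, whereas simulations point to $0.3$. The distance between proof and truth is the concern on which~\cite{Gacs12} ends, and~\cite{Grimmett09} asks for which $p$ one has $\psi(p)>0$. We know of no earlier result that describes these models up to their thresholds. The following three theorems do so.

\begin{theorem}\label{thm:embed}
For every $M$, either $\rho_n(M)$ decays exponentially in $n$, or $\rho(M+1)>0$.
\end{theorem}

So if $M_c$ is the least gap that works, the decay is exponential for all $M\le M_c-2$. It also follows that an embedding with $o(n)$ errors can be replaced by an exact one, at the price of one unit of gap (Corollary~\ref{cor:errors}). The theorem has versions in which $Y$ is any stationary ergodic sequence, or a fixed word (Remark~\ref{rem:words}).

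\begin{theorem}\label{thm:sharp}
With positive constants $c,C$ depending on $p$, the following hold for all $n\ge1$.
\begin{enumerate}
\item[(a)] If $p>p_c$ then $\psi_n(p)\le Ce^{-cn}$.
\item[(b)] If $p=p_c$ then $\psi_n(p)\ge c/n$.
\item[(c)] If $p<p_c$ then $\psi_n(p)-\psi(p)\le Cn^{-c}$.
\end{enumerate}
\end{theorem}

In (c) one cannot expect more than a power, for the reason explained in~\cite{Gacs04}.

\begin{theorem}\label{thm:comp}
There is an algorithm that, given a rational $\eps>0$, outputs an interval of length less than $\eps$ containing $p_c$.
\end{theorem}

Behind Theorem~\ref{thm:comp} is a hierarchical construction that can be started at \emph{every} $p<p_c$, from hypotheses that a finite computation can check. We make no claim that the computation is practical.

For independent percolation, sharpness is due to Kesten~\cite{Kesten} in the plane and to Menshikov~\cite{Menshikov} and Aizenman and Barsky~\cite{AB} in general. Computability is proved in H\"aggstr\"om~\cite{Haggstrom}. In our models a single letter governs a whole line of the lattice, so disjoint paths read the same letters and those arguments do not carry over.

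Our proof of Theorems~\ref{thm:embed} and~\ref{thm:sharp} has no induction on scales. Unless survival is exponentially unlikely, a word that is crossed with probability less than $s$ occurs with frequency $O(s)$. We then fix $Y$, and use an influence inequality in $X$ alone to make crossings at two different speeds very likely at every dyadic scale. These crossings intersect and form an infinite path. The use of influences for planar sharpness follows~\cite{FK,BR}, the local modification in Lemma~\ref{lem:enhance} is in the manner of~\cite{AG}, and chaining crossings of different slopes goes back to~\cite{Durrett}.

For Theorem~\ref{thm:comp} we borrow walls, holes and traps from~\cite{Gacs04,Gacs11,Gacs12}, and from~\cite{BasuSly} the idea of measuring an obstacle by its conditional crossing probability. Those papers need holes to be more frequent than walls by a large power. Near $p_c$ we can count only on some power greater than 1, and our recursion, which resembles that of~\cite{DR}, works with any such power.

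Section~\ref{sec:paths} sets up paths and walls. Section~\ref{sec:appl} states the main lemma and derives Theorems~\ref{thm:embed} and~\ref{thm:sharp}. Sections~\ref{sec:raise} and~\ref{sec:mainproof} prove that lemma. Section~\ref{sec:scale} contains the scale-up, and Section~\ref{sec:test} the finite test and the proof of Theorem~\ref{thm:comp}.

\section{Paths and walls}\label{sec:paths}

\subsection{Notation}

We extend $X$ and $Y$ to i.i.d.\ sequences indexed by $\Z$, and write $y(m,n]$ for the word $(y(m+1),\dots,y(n))$. The letters $c,C$ denote positive constants that may change from line to line. They may depend on the model, but not on lengths or on the words considered.

\subsection{The two models}

\begin{definition}[Steps and paths]\label{def:path}
Let $a\le a'$ be integers and $b$ a letter.
\begin{itemize}
\item In model $\cE_M$, the step $a\to a'$ is \df{open for} $b$ if $1\le a'-a\le M$ and $X(a')=b$.
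\item In model $\cC_p$, where $X$ has density $p$, it is open for $b$ if $X(i)=0$ for $a<i<a'$ and, in case $b=1$, also $a'>a$ and $X(a')=0$.
\end{itemize}
A \df{path along} $y(m,n]$ is a sequence $a_m\le\dots\le a_n$ in which $a_{j-1}\to a_j$ is open for $y(j)$. For a word $w$ of length $n$, let $\rho(w)$ be the probability that some path along $w$ starts at 0, and $H(w)$ the probability that one starts in $[0,n)$.
\end{definition}

In $\cC_p$ a step deletes the zeros strictly between $a$ and $a'$ and pairs $b$ with $X(a')$; if $a'=a$ it deletes $b$. Thus $\rho_n(M)$ and $\psi_n(p)$ both equal $\E\rho(Y(0,n])$ in the respective models. By K\"onig's lemma they decrease to $\rho(M)$ and $\psi(p)$. In $\cC_p$, replacing a 1 by a 0 in either sequence destroys no path. In both models the step $a\to a'$ depends only on $X(a,a']$, and $H(w)/n\le\rho(w)\le H(w)$.

There are $q\in(0,1)$ and an integer $V$ such that for every word $w$ of length $n$,
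\begin{equation}\label{eq:speed}
\rho(w)\ge q^n,\qquad
\Prob\{\text{some path along $w$ has }a_0\le0,\ a_n>Vn\}\le q^n/2 .
\end{equation}
In $\cE_M$ take $V=M$ and let $q$ be the least probability of a letter of $X$. In $\cC_p$ take $q=1-p$. Each step passes at most one 1, so the second event forces $X(0,Vn]$ to contain at most $n$ ones. This has probability at most $2^n(1-p/2)^{Vn}$. So $V$ can be computed from $p$, and can be kept fixed in a neighborhood of any $p$.

Two paths $(a_j)$, $(a'_j)$ along the same word \df{cross} between times $s<t$ if $(a_s-a'_s)(a_t-a'_t)\le0$.

\begin{lemma}[Switching]\label{lem:switch}
In this case there is a $j\in(s,t]$ such that following the first path up to time $j-1$ and the second from time $j$ on gives a path.
\end{lemma}
\begin{proof}
They cross between $j-1$ and $j$ for some such $j$, so their $j$th steps are nested. If $a\le e\le e'\le a'$ and the steps $a\to a'$, $e\to e'$ are open for $b$, then by Definition~\ref{def:path} so are $a\to e'$ and $e\to a'$.
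\end{proof}

\begin{lemma}\label{lem:stop}
Let $w_1,\dots,w_m$ be words and $A_1,\dots,A_m$ finite sets of integers. The probability that there are paths along $w_1,\dots,w_m$, the $i$th starting in $A_i$ and not to the left of the end of the previous one, is at most
\[
\prod_i\Prob\{\text{some path along $w_i$ starts in }A_i\}.
\]
Also, $\rho(w_1w_2)\ge\rho(w_1)\rho(w_2)$.
\end{lemma}
\begin{proof}
Let $\tau_0=-\infty$, and let $\tau_i$ be the least endpoint of a path along $w_i$ that starts in $A_i\cap[\tau_{i-1},\infty)$. These are stopping times for $X$, and all are finite on the event in question. Paths starting at or after $\tau_{i-1}$ read only letters after $\tau_{i-1}$, which are fresh. This gives the upper bound. For the lower bound take $A_1=\{0\}$ and start again from $\tau_1$.
\end{proof}

\subsection{Walls}

\begin{definition}
A word $w$ is an \df{$s$-wall} if $H(w)<s$. Put $\kappa=11(V+1)$. We say that \df{walls are rare} if
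\begin{equation}\label{eq:rare}
\Prob\{Y(0,n]\text{ is an $s$-wall}\}\le\kappa s\qquad\text{for all }n\ge1,\ s>0 .
\end{equation}
\end{definition}

\begin{lemma}\label{lem:walls}
If walls are not rare, then $\E\rho(Y(0,N])$ decays exponentially in $N$.
\end{lemma}
\begin{proof}
Let $Y(0,n]$ be an $s$-wall with probability $u>\kappa s$. Suppose that a word $y$ of length $N$ contains $m\ge uN/(2n)$ disjoint $s$-walls of length $n$. A path along $y$ from 0 with $a_N\le VN$ enters the $i$th of them in some interval $[k_in,(k_i+1)n)$, where $0\le k_1\le\dots\le k_m\le VN/n$. Since $m\le N/n$, there are at most $(e(V+1)N/(nm))^m$ such sequences. By~\eqref{eq:speed} and Lemma~\ref{lem:stop},
\begin{equation}\label{eq:decay}
\rho(y)\le q^N+\Bigl(\frac{e(V+1)Ns}{nm}\Bigr)^m\le q^N+2^{-uN/(2n)} .
\end{equation}
Cutting $Y(0,N]$ into blocks of length $n$ shows that it contains this many walls, except with exponentially small probability.
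\end{proof}

\section{Application to the theorems}\label{sec:appl}

We compare a \df{base} model with an \df{improved} one. The pair is either $\cE_M,\cE_{M+1}$ with the same law of $X$, or $\cC_p,\cC_{p'}$ with $0<p'<p$. Until the end of Section~\ref{sec:mainproof}, the function $H$ refers to the base model.

\begin{definition}
Given $\eps,v>0$, an infinite word $y$ is \df{regular at scale} $L$ if $H(y(L,4L])\ge L^{-\eps}$ and, in the compatibility problem, $y(L,2L]$ contains at least $vL$ ones. In the embedding problem we set $v=1$. In both cases every path along $y(L,2L]$ advances by at least $vL$.
\end{definition}

\begin{lemma}[Main]\label{lem:main}
There is an $\eps>0$, depending only on the two models, such that the following holds for every $v>0$ and all large $L_0$. Let $y$ be regular at all scales $2^kL_0$, $k\ge0$, and let $z_0,z_1$ be real numbers. With probability at least $1-CL_0^{-3\eps}$, the improved model has an infinite path along $y(L_0,\infty)$ that crosses, between times $L_0$ and $2L_0$, every path $(a'_j)$ with
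\[
|a'_{L_0}-z_0|\le L_0^{1-\eps},\qquad |a'_{2L_0}-z_1|\le L_0^{1-\eps}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:embed}]
By Lemma~\ref{lem:walls} we may assume that walls are rare in $\cE_M$. Then $Y$ fails to be regular at scale $L$ with probability at most $\kappa L^{-\eps}$. So almost every $y$ is regular at all large scales $2^k$. For such a $y$ and a large $L_0=2^k$, the main lemma gives an infinite path along $y(L_0,\infty)$ in $\cE_{M+1}$ with positive probability. There are countably many starting points and $X$ is stationary, so with positive probability such a path starts at $L_0$. This event is independent of the event $X(0,L_0]=y(0,L_0]$, and together they give an embedding.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Suppose that walls are rare in $\cC_p$, and let $p'<p$. We claim that
\begin{equation}\label{eq:claim}
\psi(p')>0,\qquad \psi_n(p')-\psi(p')\le Cn^{-\eps}.
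\end{equation}
By monotonicity, \eqref{eq:rare} remains true when the density of $Y$ is lowered to $p'$. With $v=p'/2$, the sequence $Y$ is therefore regular at all scales $2^kL_0$ except with probability $CL_0^{-\eps}$. Positivity follows as above, with $X(0,L_0]$ now required to consist of zeros.

Next fix such a regular $y$. By~\eqref{eq:speed}, except with exponentially small probability, all paths from 0 have $a_{2L_0}\le CL_0$. Their positions at times $L_0$ and $2L_0$ are then within $L_0^{1-\eps}$ of one of $O(L_0^{2\eps})$ fixed pairs $(z_0,z_1)$. Apply the main lemma to each pair. By Lemma~\ref{lem:switch}, except with probability $CL_0^{-\eps}$, a path of length $2L_0$ from 0 yields an infinite one. This proves~\eqref{eq:claim}.

If $p>p_c$, then~\eqref{eq:claim} shows that walls are not rare at $p$, and Lemma~\ref{lem:walls} gives (a). The same lemma shows that walls are rare at every density below $p_c$, so~\eqref{eq:claim} gives (c).

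For a word $w$ of length $n$, restricting the paths in the definition of $H(w)$ to end before $R$ turns $H(w)$ into a polynomial in $p$. The error is at most the probability that $X(n,R-1]$ has at most $n$ ones. So $H(w)$ is continuous in $p$, and a violation of~\eqref{eq:rare} at $p_c$ would persist slightly below $p_c$. Hence walls are rare at $p_c$. Taking $s=1/(2\kappa)$ and using $\rho(w)\ge H(w)/n$ gives $\psi_n(p_c)\ge1/(4\kappa n)$.
\end{proof}

\begin{corollary}\label{cor:errors}
Let $e_n$ be the least number of letters of $Y(0,n]$ that must be changed to obtain a path from 0. If $e_n/n\to0$ in probability in $\cE_M$, then $\rho(M+1)>0$. In $\cC_p$ with $p>p_c$, we have $e_n\ge cn$ except with exponentially small probability.
\end{corollary}
\begin{proof}
Given a word $w$ of length $n$, the probability that $Y(0,n]$ differs from $w$ in at most $\alpha n$ places is at most $e^{g(\alpha)n}\,\Prob\{Y(0,n]=w\}$, where $g(\alpha)\to0$ as $\alpha\to0$. Hence $\Prob\{e_n\le\alpha n\}\le e^{g(\alpha)n}\,\E\rho(Y(0,n])$. Now apply Theorems~\ref{thm:embed} and~\ref{thm:sharp}.
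\end{proof}

\begin{remark}\label{rem:words}
Let $Y$ be merely stationary and ergodic, and independent of $X$. If~\eqref{eq:rare} fails, the ergodic theorem and a greedy choice supply the disjoint walls needed for~\eqref{eq:decay}. The proof of Theorem~\ref{thm:embed} then shows that either $\rho(Y(0,n])$ decays exponentially almost surely, or almost every realization of $Y$ is $(M+1)$-embeddable with positive probability.

Also, in $\cE_M$ we have $\rho(y(0,4L])\le M\,H(y(L,4L])$. So any fixed word with $\rho(y(0,n])\ge n^{-\eps/2}$ for all large $n$ is $(M+1)$-embeddable with positive probability.
\end{remark}

\section{Raising the crossing probability}\label{sec:raise}

\subsection{Influences}

Consider a product measure on $\Omega^{\Z}$, where $\Omega$ is finite and all its points have positive mass. Let $B$ be an event depending on finitely many coordinates. The \df{influence} $I_i(B)$ is the probability that some change of the $i$th coordinate changes whether $B$ occurs. We use the inequality of~\cite{BKKKL} in the form stated in~\cite[Section 2]{GJN}: for an absolute constant $c_0>0$ and $0<\Prob(B)<1$,
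\begin{equation}\label{eq:kkl}
\sum_iI_i(B)\ge c_0\,\Prob(B)(1-\Prob(B))\log\frac1{\max_iI_i(B)} .
\end{equation}
Let $\tau$ denote the shift.

\begin{lemma}\label{lem:boost}
Let $\Prob_\delta$, $\delta\in[\delta_1,\delta_2]$, be i.i.d.\ measures on $\Omega^\Z$ giving each point of $\Omega$ mass at least $\mu>0$. Let $A$ depend on finitely many coordinates, and put $B=\bigcup_{t=0}^{T-1}\tau^tA$. Assume
\begin{equation}\label{eq:russo}
\sum_iI_i(B)\le D\,\frac{d}{d\delta}\Prob_\delta(B)\qquad(\delta_1\le\delta\le\delta_2).
\end{equation}
If $T\ge T_0$ then $1-\Prob_{\delta_2}(B)\le T^{-c}/\Prob_{\delta_1}(A)$. Here $c>0$ and $T_0$ depend only on $\mu$, $D$ and $\delta_2-\delta_1$.
\end{lemma}
\begin{proof}
The events $\tau^uA\setminus\bigcup_{0\le t<u}\tau^tA$, $u\ge0$, are disjoint. Shifting them by $\tau^{-u}$ shows that their probabilities decrease with $u$. The one with $u=T$ contains $\tau B\setminus B$. Hence the symmetric difference of $B$ and $\tau B$ has probability at most $2/T$, and so
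\[
|I_{i+1}(B)-I_i(B)|\le 2/(\mu T).
\]
Let $m$ be the largest influence. If $m\ge T^{-1/4}$, then at least $\mu Tm/4$ coordinates have influence at least $m/2$, and the sum of the influences is at least $\mu\sqrt T/8$. If $m<T^{-1/4}$, use~\eqref{eq:kkl}. In both cases, for large $T$, the sum is at least $(c_0/4)\Prob_\delta(B)(1-\Prob_\delta(B))\log T$. By~\eqref{eq:russo}, the logarithm of $\Prob_\delta(B)/(1-\Prob_\delta(B))$ has derivative at least $(c_0/4D)\log T$. Integrate.
\end{proof}

\subsection{Between two consecutive gaps}

The embedding problem has no continuous monotone parameter, so we supply one. Attach to each $i\in\Z$, besides $X(i)$, a spare letter $X'(i)$ with the same law, a fair bit $\zeta(i)$, and a bit $\xi(i)$ that equals 1 with probability $\delta$. All of these are independent. Site $i$ is \df{double} if
\[
\xi(i)=\zeta(i)=1,\qquad \zeta(i-1)=\dots=\zeta(i-M)=0 .
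\]
Double sites are more than $M$ apart. Every site \df{offers} its letter $X(i)$, and a double site also offers $X'(i)$. An \df{enhanced path} is defined like a path of $\cE_M$, except that a step for $b$ may end at any site offering $b$.

\begin{lemma}\label{lem:enhance}
Let $B$ be the event that some sequence from a given finite family is an enhanced path along a given finite word. Then~\eqref{eq:russo} holds for $\delta\in[1/4,1/2]$, with $D$ depending only on $M$ and the law of $X$.
\end{lemma}
\begin{proof}
The event is increasing in each $\xi(j)$. By Russo's formula, its derivative is the sum over $j$ of the probability that $\xi(j)$ is pivotal. Let $\omega_0\notin B$ and $\omega_1\in B$ differ only at site $i$, and let $U=[i-M,i+M]$. We show that a modification within $U$ makes some $\xi(j)$, $j\in U$, pivotal.

Turn off the bits $\xi(j)$, $j\in U$, of $\omega_1$ one at a time. If this ever destroys $B$, we are done. Otherwise turn them off in $\omega_0$ too. The first configuration is still in $B$ and the second is not. They offer the same letters at all sites other than $i$. In the second, set $\zeta(i)=1$ and $\zeta(i-1)=\dots=\zeta(i-M)=0$, and let $X'(i)$ be the letter $X(i)$ of $\omega_1$. No offer changes, since only sites of $U$ could be affected. Turning on $\xi(i)$ now makes every site offer all that it offers in the first configuration. So $\xi(i)$ is pivotal.

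A modification within $U$ changes probabilities by a bounded factor. Therefore $I_i(B)\le C\sum_{j\in U}\Prob_\delta\{\xi(j)\text{ is pivotal}\}$. Sum over $i$.
\end{proof}

\subsection{Two speeds}

\begin{lemma}\label{lem:two}
There are $\eps>0$ and $1\le\lambda_1<\lambda_2$, depending only on the two models, with the following property. Let $L$ be large, $r=\lceil L^{1-\eps}\rceil$, and let $y$ be regular at scale $L$. Then there are $u_0,u_1,u_2$ with $u_1-u_0\ge vL/2$ such that for each $\lambda\in\{\lambda_1,\lambda_2\}$ and each real $z$, with probability at least $1-CL^{-3\eps}$, the improved model has a path along $y(L,4L]$ with
\[
|a_{2^iL}-(z+\lambda u_i)|\le Cr\qquad(i=0,1,2).
\]
\end{lemma}
\begin{proof}
By stationarity we may take $z=0$. We will have $\eps\le1/5$. By~\eqref{eq:speed}, with probability at least $L^{-\eps}/2$ the base model has a path along $y(L,4L]$ within $[0,3(V+1)L]$. Cut this range into $O(L^\eps)$ intervals of length $r$. For some $u_0,u_1,u_2$, the event
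\[
A=\{\text{there is a path along $y(L,4L]$ with $a_{2^iL}\in[u_i,u_i+r)$ for }i=0,1,2\}
\]
has probability at least $L^{-5\eps}$. As $A$ is nonempty, $u_1-u_0\ge vL-r$. Let $B$ be the union of the shifts of $A$ to the right by $0,\dots,r-1$. On $B$ there is a path with $a_{2^iL}\in[u_i,u_i+2r)$.

\emph{Compatibility.} Let $p''=(p+p')/2$. The event $B$ is decreasing, so Russo's formula gives~\eqref{eq:russo} with $D=1$ as the density goes down from $p$ to $p''$. By Lemma~\ref{lem:boost}, at density $p''$ the event $B$ fails with probability at most $r^{-c}L^{5\eps}$. Here $c$ does not depend on $\eps$, so for small $\eps$ this is at most $L^{-3\eps}$. By monotonicity the same bound holds at density $p'$, which gives the claim for $\lambda_1=1$.

Now let $X$ have density $p''$, and build a new sequence on the positive integers. Each position independently receives an inserted 0 with probability $1-p'/p''$, and otherwise the next letter of $X$. The new sequence is i.i.d.\ with density $p'$. Let $\phi(a)$ be the new position of $X(a)$, with $\phi(0)=0$. Then $\phi$ maps paths to paths. Put $\lambda_2=p''/p'$. By Chebyshev's inequality, $|\phi(u)-\lambda_2u|\le r$ at the six points $u=u_i,u_i+2r$, except with probability $CL/r^2\le CL^{-3\eps}$. Since $\phi$ is increasing, the claim follows for $\lambda_2$.

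\emph{Embedding.} Define $A$ and $B$ with enhanced paths, which can only increase their probabilities. By Lemmas~\ref{lem:boost} and~\ref{lem:enhance}, for small $\eps$ we have $\Prob_\delta(B)\ge1-L^{-3\eps}$ for $\delta=1/2$, and hence also for $\delta=1$. Write down $X(1),X(2),\dots$, inserting $X'(i)$ after $X(i)$ whenever $i$ is double. The letters are independent of the bits, so the new sequence has the law of $X$.

Let $\phi(a)$ again be the new position of $X(a)$. An enhanced path becomes a path in the new sequence, with $a$ replaced by $\phi(a)$ or $\phi(a)+1$ according to the letter used. A step $a\to a'$ gets longer by at most the number of double sites in $[a,a']$, which is at most 1. So the new path is a path of $\cE_{M+1}$. Finally, $\phi(u)$ has mean $(1+\delta2^{-M-1})u+O(1)$ and variance $O(u)$. Chebyshev's inequality gives the claim for $\lambda_1=1+2^{-M-2}$ and $\lambda_2=1+2^{-M-1}$.
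\end{proof}

\section{Proof of the main lemma}\label{sec:mainproof}

Let $L_k=2^kL_0$. For $k=0,1,\dots$ we apply Lemma~\ref{lem:two} at scale $L_k$, choosing $\lambda$ and $z$ from a pair of targets $(z_0,z_1)$. For $k=0$ the targets are the given ones.

The numbers $\lambda_1(u_1-u_0)$ and $\lambda_2(u_1-u_0)$ differ by at least $(\lambda_2-\lambda_1)vL_k/2$. So we can choose $\lambda$ with
\[
|\lambda(u_1-u_0)-(z_1-z_0)|\ge(\lambda_2-\lambda_1)vL_k/4 .
\]
Choose $z$ so that the differences $z+\lambda u_0-z_0$ and $z+\lambda u_1-z_1$ add up to 0. They then have opposite signs, and absolute value at least $(\lambda_2-\lambda_1)vL_k/8$. The targets for $k+1$ are $(z+\lambda u_1,z+\lambda u_2)$. All these choices depend on $y$ but not on $X$.

Except with probability $\sum_kCL_k^{-3\eps}\le CL_0^{-3\eps}$, Lemma~\ref{lem:two} gives a path $P_k$ for every $k$. Since $L_k^{1-\eps}=o(L_k)$, for large $L_0$ the path $P_k$ crosses, between times $L_k$ and $2L_k$, every path that is within $CL_k^{1-\eps}$ of its two targets. For $k=0$ this is the crossing property in the lemma. For $k\ge1$ it applies to $P_{k-1}$, so we can switch from $P_{k-1}$ to $P_k$ at a time in $(L_k,2L_k]$. These time intervals are disjoint. The result is an infinite path that agrees with $P_0$ up to time $2L_0$. \qed

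\section{The scaled-up structure}\label{sec:scale}

From now on we consider the compatibility problem, with both densities equal to a rational $p$.

\subsection{Beams}

Let $\cG$ be the directed graph on $\Z^2$ with an edge from $(i,j)$ to $(i+1,j)$ if $X(i+1)=0$, to $(i,j+1)$ if $Y(j+1)=0$, and to $(i+1,j+1)$ if $X(i+1)Y(j+1)=0$. Recording where a directed path first reaches each height gives a path along $Y$ in the earlier sense, and all such paths arise in this way. A \df{path} now means a directed path of $\cG$, drawn as a polygon. The model is symmetric in $X$ and $Y$.

In the coordinates $t=x+y$ (\df{time}) and $d=x-y$, a path is the graph of a 1-Lipschitz function of $t$. Edges do not cross, so we can change from one path to another wherever they meet. Distances refer to the maximum norm in $x,y$.

\begin{definition}[Beams and squares]
The \df{beam} of length $\ell$, slope $s$ and thinness $\eta$ \df{based} at $(t_0,d_0)$ is the set
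\[
\{t_0\le t\le t_0+\ell,\ \ |d-d_0-s(t-t_0)|\le\eta\ell\}.
\]
It is \df{crossed} if some path stays in it from time $t_0$ to time $t_0+\ell$. Let $\ell$ be a positive integer, $0<\sigma\le1$ and $0<\eta\le\sigma/32$. The \df{square} in \df{column} $i$ and \df{row} $j$ is $[i\ell,(i+1)\ell]\times[j\ell,(j+1)\ell]$. It is \df{$(\ell,\sigma,\eta)$-open} if all beams of length $\ell$, slope $\pm\sigma$ and thinness $\eta$ based at its points are crossed. Otherwise it is \df{closed}.
\end{definition}

Openness depends only on the letters in columns $i-2,\dots,i+2$ and rows $j-2,\dots,j+2$. It is preserved when ones are replaced by zeros.

\begin{lemma}[Steering]\label{lem:steer}
Let $f$ and $g$ be paths, defined at least on $[t_1-\ell/4,t_1]$ and $[t_2,t_2+\ell/4]$ respectively, with
\begin{equation}\label{eq:steer}
|g(t_2)-f(t_1)|\le(\sigma-16\eta)(t_2-t_1)-\ell .
\end{equation}
Suppose that all squares within distance $2\ell$ of the segment from $(t_1,f(t_1))$ to $(t_2,g(t_2))$ are open. Then there is a path that agrees with $f$ up to time $t_1-\ell/4$, agrees with $g$ from time $t_2+\ell/4$, and stays within $2\ell$ of the segment in between.
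\end{lemma}
\begin{proof}
Through the midpoint of the chord of $f$ over $[t_1-\ell/4,t_1]$ draw a line of slope $\pm\sigma$, with sign opposite to that of the chord (either sign if the chord has slope 0). At the two ends of this interval the line is on opposite sides of $f$, and differs from it by at least $\sigma\ell/8>\eta\ell$. Its value $d_1$ at $t_1$ is within $\ell/4$ of $f(t_1)$. Construct a line for $g$ in the same way, with value $d_2$ at $t_2$.

Put $T=t_2-t_1$. By~\eqref{eq:steer}, $T\ge\ell$ and $|d_2-d_1|\le(\sigma-16\eta)T$. A zigzag of slopes $\pm\sigma$ from $(t_1,d_1)$ to $(t_2,d_2)$ must ascend and descend for total times $(T\pm(d_2-d_1)/\sigma)/2$. Both are at least $8\eta T/\sigma$. Divide each into $N$ or $N+1$ equal parts, $N=\lceil2T/\ell\rceil$, so that the sides alternate and the first and last lie on our two lines. Every side lasts between $2\eta\ell/\sigma$ and $\ell/2$. The zigzag stays within $\ell$ of the segment.

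Cover each side by a beam based on its line, at time $\ell/4$ before the side begins. These beams are crossed. The crossing paths of two consecutive beams meet within time $\eta\ell/\sigma$ of their corner, so the meetings occur in the right order. The first of these paths meets $f$ during $[t_1-\ell/4,t_1]$, and the last meets $g$ during $[t_2,t_2+\ell/4]$.
\end{proof}

\subsection{Levels}

Fix rationals $\sigma_0\in(0,1/2]$ and $\theta_0\in(1,2]$, and put
\[
\theta_*=\frac{1+\theta_0}2,\qquad \beta=\frac{1+1/\theta_*}2,\qquad \gamma=\frac{1-\beta}5,\qquad G=7+\lceil4/\sigma_0\rceil .
\]
Note that $\beta<1<\beta\theta_*$. Given positive integers $K_0$ and $\ell_0$, define
\begin{gather*}
K_k=2^kK_0,\qquad \ell_{k+1}=K_k\ell_k,\qquad \eta_k=K_k^{-\gamma},\\
\sigma_{k+1}=\sigma_k-17\eta_k,\qquad \theta_{k+1}=\theta_k-K_k^{-\gamma/6}.
\end{gather*}
For large $K_0$ we have $\sigma_k\ge\sigma_0/2$, $\eta_k\le\sigma_k/32$ and $\theta_k\ge\theta_*$ for all $k$. The squares of \df{level} $k$ have side $\ell_k$, and their openness refers to $(\ell_k,\sigma_k,\eta_k)$. We omit the index $k$, and mark objects of level $k+1$ with a prime.

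\begin{definition}[Islands]
A row is \df{bad} if, given $Y$, a square in it is closed with conditional probability greater than $K^{-3}$. Otherwise it is \df{good}. Bad columns are defined in the same way, given $X$. A finite interval $I$ of rows is an \df{island} if its first and last rows are bad and it contains no $G$ consecutive good rows. A maximal island is a \df{cluster}.

For an interval $I$ of $|I|$ rows, let $I^+$ be $I$ with three more rows on each side. Let $h(I)$ be the conditional probability, given $Y$, that some path goes from the bottom of $I^+$ to its top, starting at an abscissa in $[0,\ell)$. The \df{weight} of $I$ is
\[
\omega(I)=e^{|I|}h(I)^{-\theta}.
\]
We call $I$ \df{light} if $\omega(I)\le K^{\beta\theta}$, and \df{heavy} otherwise.
\end{definition}

A light interval has $|I|\le2\log K$ and $h(I)\ge K^{-\beta}$. The induction carries a single inequality.

\begin{condition}\label{cond:level}
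Summing over all intervals $I$ that begin with row 0,
\[
\sum_I\E\bigl[\omega(I)\,\one\{I\text{ is an island}\}\bigr]\le K^{-5}.
\]
\end{condition}

\begin{lemma}[Scale-up]\label{lem:scale}
From $p,\sigma_0,\theta_0$ one can compute a $K_0$ such that, for every $\ell_0$ and $k$, Condition~\ref{cond:level} at level $k$ implies the same condition at level $k+1$.
\end{lemma}

The rest of the section proves this. Constants may depend on $p,\sigma_0,\theta_0$, but not on $K$ or $\ell$. All of them are explicit, and $K$ is only required to satisfy finitely many elementary inequalities involving them. This is why $K_0$ can be computed.

Assume the condition at level $k$. A given row is then bad with probability at most $K^{-5}$, and by symmetry so is a given column. Because of the factor $e^{|I|}$, almost surely each bad row lies in a cluster. Distinct clusters are separated by at least $G$ good rows.

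A \df{hole} for $I$ at column $i$ is a path from the bottom of $I^+$ to its top that starts in $[i\ell,(i+1)\ell)$ and ends at abscissa at most $(i+1+V|I^+|)\ell$. By~\eqref{eq:speed}, given $Y$ such a hole exists with probability at least $h(I)/2$. Holes at columns $C|I|$ apart are conditionally independent.

\subsection{Bad rows of the next level}

The \df{window} of a square of level $k+1$ is the $7\times7$ block of such squares centered on it. The window of a row of level $k+1$ consists of the corresponding seven rows. A \df{trap} is a closed square of level $k$ whose row and column are both good. A row of level $k+1$ is \df{fragile} if, given $Y$, the window of a square in it contains at least $K^\gamma$ traps with conditional probability greater than $K^{-4}$. Rows at mutual distances at least 9 are fragile independently.

\begin{lemma}\label{lem:fragile}
A given row is fragile with probability at most $\exp(-K^{\gamma/3})$.
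\end{lemma}
\begin{proof}
Any $K^\gamma$ traps occupy at least $K^{\gamma/2}$ columns or that many rows. So they include $m=\lceil K^{\gamma/2}/5\rceil$ traps whose columns are pairwise at least 5 apart, or $m$ whose rows are. In the first case condition on $Y$, in the second on $X$. Either way, $m$ specified squares of this kind are all traps with probability at most $K^{-3m}$. The probability of $K^\gamma$ traps in a window is therefore at most $2(49/K)^m$. Apply Markov's inequality.
\end{proof}

\begin{lemma}\label{lem:explain}
If a row of level $k+1$ is bad and not fragile, then its window meets two clusters or a heavy cluster.
\end{lemma}
\begin{proof}
Fix $Y$ such that the row is not fragile and its window meets at most one cluster $I$, which is light. Fix a square in the row, and let $\Delta=\lceil K^{1-3\gamma}\rceil$. Consider the event that in the window of this square
\begin{itemize}
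\item all columns of level $k$ are good;
\item there are fewer than $K^\gamma$ traps;
\item among any $\Delta$ consecutive columns there is one with a hole for $I$ (if $I$ exists).
\end{itemize}
Any $\Delta$ columns allow $\Delta/(C\log K)$ independent attempts at a hole, and $\Delta K^{-\beta}\ge K^{2\gamma}$. So the event fails with conditional probability at most
\[
7K\cdot K^{-5}+K^{-4}+7K\exp(-K^\gamma)\le(2K)^{-3}.
\]
It remains to show that on this event the square is open.

Take a beam of level $k+1$ based in the square at time $t_0$. Draw $\lceil K^\gamma\rceil$ lines parallel to its axis, displaced from it by consecutive multiples of $C_1\Delta\ell$. A \df{corridor} is the $C_2\Delta\ell$-neighborhood of the part of such a line between times $t_0-2\ell'$ and $t_0+3\ell'$. Here $C_2$ is a large constant, and $C_1$ is so much larger that no square of level $k$ meets two corridors. The corridors lie in the window. Since $K^\gamma\Delta\ell\ll\eta'\ell'$, they lie in the beam between times $t_0$ and $t_0+\ell'$. One corridor meets no trap. All squares meeting it are open, except possibly those in the rows of $I$. Let $\Lambda$ be its line.

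Suppose that $\Lambda$ enters $I^+$ at a time in $[t_0-\ell',t_0+2\ell']$. Take a hole starting within $\Delta$ columns of this place. Take also paths crossing beams of level $k$ based on $\Lambda$ at times $t_0-2\ell'$ and $t_0+3\ell'$. By Lemma~\ref{lem:steer}, join the first of these paths to the start of the hole, and the end of the hole to the second. The two segments lie below and above $I^+$, so the squares needed are open. Their endpoints are within $O(\Delta\ell)$ of $\Lambda$, they last at least $\ell'/2$, and $\Lambda$ has slope $\pm(\sigma-17\eta)$. Thus~\eqref{eq:steer} follows from $\eta\ell'\gg\Delta\ell$.

If there is no cluster, or $\Lambda$ enters $I^+$ at another time, join directly two such paths based at times $t_0-\ell'/2$ and $t_0+3\ell'/2$. In either case the resulting path stays in the corridor, so it crosses the beam.
\end{proof}

\subsection{Probability bounds}

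Let $I'$ be an interval of $L$ rows of level $k+1$. Let $J$ be $I'$ with five more such rows on each side, viewed as an interval of rows of level $k$. Let $J_1<\dots<J_s$ be the clusters meeting $J$, and $S=\sum_i|J_i|$.

\begin{lemma}\label{lem:cost}
We have
\begin{equation}\label{eq:cost1}
h'(I')\ge C^{-L}\prod_{i=1}^s\frac{c\,h(J_i)}{|J_i|^2}.
\end{equation}
If $s=1$ and $S\le\sqrt K$, then, with $c_L>0$ depending also on $L$,
\begin{equation}\label{eq:cost2}
h'(I')\ge c_L\min\{1,\,Kh(J_1)/|J_1|\}.
\end{equation}
\end{lemma}
\begin{proof}
Fix $Y$. All events below are preserved when ones of $X$ are replaced by zeros. By Harris's inequality, the probability of their intersection is at least the product of their probabilities.

For each $J_i$ we can prescribe both the starting and the ending column of a hole, and keep a probability of at least $c\,h(J_i)/|J_i|$. Place these holes one after the other, so that the column where one ends and the column where the next starts lie on a common diagonal of squares. The gap between them spans at least $G-6$ rows. Across it, $d$ changes by at most $\ell$ and $t$ by at least $8\ell/\sigma_0$, so~\eqref{eq:steer} holds. The holes are thus joined if the squares within bounded distance of these diagonals, in the good rows between the clusters, are open.

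If $J_1^+$ does not reach down to the bottom of $(I')^+$, continue the diagonal backwards from the first hole to $K$ rows below $(I')^+$. Join on a path crossing a beam based there. Do the same at the top. If $s=0$, use two such beams on one diagonal.

In all we have required $O(KL)$ squares in good rows to be open. So with probability at least
\[
(1-K^{-3})^{CKL}\prod_i c\,h(J_i)/|J_i|
\]
there is a path across $(I')^+$. It meets the bottom of $(I')^+$ in one of $C(L+S/K)$ columns of level $k+1$ determined by $Y$. By stationarity of $X$, dividing by this number gives a lower bound on $h'(I')$. This proves~\eqref{eq:cost1}.

For~\eqref{eq:cost2}, make $cK/|J_1|$ independent attempts at a hole among the columns $0,\dots,K$. One succeeds with probability at least $c\min\{1,Kh(J_1)/|J_1|\}$. Require all squares in good rows within $CKL$ squares of these attempts to be open. This has probability at least $(1-K^{-3})^{CK^2L^2}\ge c_L$. Whichever attempt succeeds can then be extended along diagonals as above, and the path meets the bottom of $(I')^+$ in one of $CL$ fixed columns of level $k+1$.
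\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:scale}]
Put $W=K^{4s}e^{S/2}$. By~\eqref{eq:cost1} and $\theta\le2$,
\[
W\,h'(I')^{-\theta}\le C^L\prod_iF(J_i),\qquad F(I)=CK^4|I|^4e^{-|I|/2}\,\omega(I).
\]
The variable $F(I)\one\{I\text{ is an island}\}$ depends only on the letters in $I^+$. These variables are therefore independent for intervals separated by at least $G$ rows. Summing over all possible families of clusters gives
\[
\E\prod_iF(J_i)\le\exp\sum_{I\cap J\ne\emptyset}\E\bigl[F(I)\one\{I\text{ is an island}\}\bigr].
\]
At most $CKL\,|I|$ intervals of length $|I|$ meet $J$. By Condition~\ref{cond:level} the last sum is at most $CKL\cdot K^4\cdot K^{-5}=CL$. Hence
\begin{equation}\label{eq:moment}
\E\bigl[W\,h'(I')^{-\theta}\bigr]\le C^L .
\end{equation}

Now let $I'$ begin with row 0. We must bound the sum over $L$ of the expectation of $e^Lh'(I')^{-\theta'}$ on the event that $I'$ is an island. An island has at least $L/G$ bad rows. We split the event into three cases.

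\emph{Case 1: at least half of the bad rows of $I'$ are fragile.} By Lemma~\ref{lem:fragile} and independence, this has probability at most $2^L\exp(-cK^{\gamma/3}L)$. We have $W\ge1$ and $1-\theta'/\theta\ge K^{-\gamma/6}/2$. So H\"older's inequality and~\eqref{eq:moment} bound the total contribution by
\[
\sum_LC^L\exp(-cK^{\gamma/6}L)\le K^{-6}.
\]

Outside Case 1, Lemma~\ref{lem:explain} shows that more than $L/(2G)$ rows of $I'$ have windows meeting a cluster. A cluster $J_i$ meets at most $9+|J_i|/K$ windows. Therefore $s\ge1$ and $s+S/K\ge cL$.

\emph{Case 2: not Case 1, and $s\ge2$ or $S>\sqrt K$.} Here $W\ge K^8$, and also $W\ge K^{4(s+S/K)}\ge K^{cL}$. So $W\ge K^{6+cL}$ with a smaller $c$. By~\eqref{eq:moment} the contribution is at most
\[
\sum_LC^LK^{-6-cL}\le K^{-6}.
\]

\emph{Case 3: not Case 1, $s=1$ and $S\le\sqrt K$.} Now $L\le C$, and $J_1$ is heavy by Lemma~\ref{lem:explain}. Thus $1\le K^{-\beta\theta}\omega(J_1)$, and~\eqref{eq:cost2} gives
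\[
e^Lh'(I')^{-\theta'}\le C\bigl(1+K^{-\theta}|J_1|^\theta h(J_1)^{-\theta}\bigr)\le CK^{-\beta\theta}\omega(J_1).
\]
There are $O(K)$ positions for the first row of $J_1$. By Condition~\ref{cond:level} the contribution is at most $CK^{1-\beta\theta_*}K^{-5}$.

Since $\beta\theta_*>1$, the three contributions add up to at most $(2K)^{-5}$ when $K$ is large.
\end{proof}

\section{The finite test}\label{sec:test}

Let $\sigma\in(0,1/2]$, $\alpha\in(1,2]$ and $A\ge1$ be rational. Put $\sigma_0=\sigma$ and $\theta_0=(1+\alpha)/2$, and take $K_0$ from Lemma~\ref{lem:scale}. For a positive integer $\ell$ and a number $\nu>0$, consider the inequalities
\begin{gather}
\E\,H(Y(0,n])^{-\alpha}<A\qquad\text{for all }n\le\ell^2,\label{eq:T1}\\
\Prob\{\text{a given square is not $(\ell,\sigma,1/K_0)$-open}\}<\nu .\label{eq:T2}
\end{gather}

\begin{lemma}\label{lem:sound}
From $p,\sigma,\alpha,A$ one can compute a rational $\nu>0$ such that, if~\eqref{eq:T1} and~\eqref{eq:T2} hold for some $\ell$, then $p\le p_c$.
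\end{lemma}
\begin{proof}
Take $\ell_0=\ell$. Let $I$ be an interval of rows of level 0, and $j=|I^+|$. If $j\le\ell$, then $h(I)\ge H(w)/j$, where $w$ is the word of $Y$ over $I^+$. So $\E h(I)^{-\alpha}\le Aj^2$. If $j>\ell$, cut $w$ into at most $2j/\ell$ words $w_i$ of length at most $\ell^2$. By Lemma~\ref{lem:stop},
\[
h(I)\ge\prod_i\rho(w_i)\ge\prod_iH(w_i)/\ell^2 ,
\]
and so $\E h(I)^{-\alpha}\le(A\ell^4)^{2j/\ell}$. In both cases $\E h(I)^{-\alpha}\le C^{|I|}$, with $C$ computable from $A$ alone.

Since $1/K_0\le\eta_0$, Markov's inequality and~\eqref{eq:T2} show that a row is bad with probability at most $K_0^3\nu$. An island contains at least $|I|/(5G)$ bad rows at mutual distances at least 5. For $\nu\le K_0^{-3}$ this gives
\[
\Prob\{I\text{ is an island}\}\le2^{|I|}(K_0^3\nu)^{|I|/(5G)}.
\]
As $\theta_0<\alpha$, H\"older's inequality yields Condition~\ref{cond:level} at level 0 once $\nu$ is below a computable bound.

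By Lemma~\ref{lem:scale} the condition holds at all levels. A square of level $k$ is therefore closed with probability at most $K_k^{-3}+K_k^{-5}<1/2$. If it is open, some path starts at one of $O(\ell_k^2)$ fixed lattice points and rises by at least $\ell_k/5$. Hence $\psi_n(p)\ge c/n^2$ for infinitely many $n$. By Theorem~\ref{thm:sharp}(a), $p\le p_c$.
\end{proof}

With this $\nu$, call $(\sigma,\alpha,A,\ell)$ a \df{certificate} for $p$ if~\eqref{eq:T1} and~\eqref{eq:T2} hold.

\begin{lemma}\label{lem:complete}
Every rational $p\in(0,p_c)$ has a certificate.
\end{lemma}
\begin{proof}
Choose $p<p_1<p_2<p_c$ with $\lambda=p_1/p\le2$.

\emph{The first inequality.} Write $p=p_2^b$ with $b>1$. An increasing event $B$ depending on finitely many letters satisfies $\Prob_p(B)\le\Prob_{p_2}(B)^b$, by~\cite[Theorem 2.38]{Grimmett99}. Apply this to the event that $Y(0,n]$ is an $s$-wall of $\cC_{p_2}$. Walls are rare at $p_2$, and every $s$-wall of $\cC_p$ is an $s$-wall of $\cC_{p_2}$. So at density $p$,
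\[
\Prob\{H(Y(0,n])<s\}\le(\kappa s)^b\qquad\text{for all }n,s,
\]
with $\kappa$ the constant belonging to $p_2$. For a rational $\alpha\in(1,\min\{b,2\})$ there is thus an $A$ for which~\eqref{eq:T1} holds for all $n$.

\emph{The second inequality.} Fix a rational $\sigma>0$ with $2\sigma\le(\lambda-1)/(\lambda+1)$. This determines $K_0$ and $\nu$. We show in four steps that the probability in~\eqref{eq:T2} tends to 0 along some sequence of values of $\ell$.

1. Let $\chi>0$ be a small multiple of $\sigma$. Every 1-Lipschitz function on $[0,1]$ is differentiable at some interior point. So it runs strictly between the long sides of some beam of thinness $\chi$, slope in $[-1,1]$ and time range within $[0,1]$. This property is open in the supremum norm. By the Arzel\`a--Ascoli theorem, finitely many beams serve for all such functions vanishing at 0. Since $\psi(p_2)>0$, one of these beams, $Q$, has the property that $nQ$ is crossed at density $p_2$ with probability at least $c$, for infinitely many $n$. We use only these $n$. By symmetry we may assume that $Q$ has slope $s\ge0$.

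2. Apply Lemma~\ref{lem:boost} to this crossing event. The coordinates are the pairs $(X(i),Y(i))$, we take $T=\lceil\sqrt n\,\rceil$, and the density goes down from $p_2$ to $p_1$. If a pair can change the event, then one of its letters is pivotal for some value of the other. So Russo's formula gives~\eqref{eq:russo}. Hence at density $p_1$, with probability tending to 1, a translate of $nQ$ by $O(\sqrt n)$ is crossed.

3. Bring the density of $X$ down to $p$ by inserting zeros, as in Lemma~\ref{lem:two}. Bring that of $Y$ down to $p$ by replacing ones with zeros. By the law of large numbers, the crossing path is carried to a path within $o(n)$ of its image under $(x,y)\mapsto(\lambda x,y)$. This map takes the slope $s$ to
\[
\bar\sigma=\frac{\lambda(1+s)-(1-s)}{\lambda(1+s)+(1-s)}\in[2\sigma,1],
\]
and distorts distances by a factor of at most 2. Let $\bar\ell$ be the integer part of one third of the length of $nQ$. If $\chi/\sigma$ is small enough, then at density $p$ a certain beam of slope $\bar\sigma$, length $2\bar\ell$ and thinness $\sigma/128$ is crossed with probability tending to 1. The same holds for its lattice translates and their mirror images. The crossing of a bounded number of these makes a given square $(\bar\ell,\bar\sigma,\sigma/32)$-open. So that event, too, has probability tending to 1.

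4. Let $\ell=R\bar\ell$, with $R$ a large integer depending only on $\sigma$ and $K_0$. Consider a square of side $\ell$. With probability tending to 1, all $O(R^2)$ squares of side $\bar\ell$ within distance $2\ell$ of it are open in the sense of step 3. Take a beam of length $\ell$ and slope $\pm\sigma$ based in it. Since $\bar\sigma-16\cdot\sigma/32\ge3\sigma/2$, Lemma~\ref{lem:steer} joins two short crossing paths based on its axis, just before and just after it. The resulting path stays within $O(\bar\ell)$ of the axis. For large $R$ the square is therefore $(\ell,\sigma,1/K_0)$-open.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comp}]
For rational $p$, each $H(w)$ can be computed to any precision, by the truncation used in the proof of Theorem~\ref{thm:sharp}. The probability in~\eqref{eq:T2} can be computed exactly. Indeed, the event depends on finitely many letters, and for given letters it says that a square is covered by finitely many rational polygons (one covering for each of the two slopes). Since~\eqref{eq:T1} and~\eqref{eq:T2} are strict, we can enumerate the rationals in $(0,1)$ that have a certificate. By Lemmas~\ref{lem:sound} and~\ref{lem:complete}, this set contains all rationals in $(0,p_c)$ and none above $p_c$.

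We can also enumerate the rationals in $(0,1)$ at which walls are not rare. A witness consists of $n$, a rational $s$, and a set of words of length $n$ with $H<s$ and total probability greater than $\kappa s$. By the proof of Theorem~\ref{thm:sharp}, this set contains all rationals in $(p_c,1)$ and none below $p_c$. Run both enumerations until they have produced two numbers less than $\eps$ apart.
\end{proof}

\section{Conclusions}

In the compatibility problem, the threshold is the point at which the wall bound~\eqref{eq:rare} stops holding, and each side of it can be recognized by a finite computation. We have not obtained useful numerical bounds in this way. We also do not know whether $\psi(p_c)>0$.

In the embedding problem, the rate of decay at the single value $M=M_c-1$ is left undecided. The finite test has not been extended to this problem, because Lemma~\ref{lem:cost} uses Harris's inequality.

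The third clairvoyant problem, the scheduling of random walks~\cite{Gacs11,BSS}, is not covered here. We lack an analogue of Lemma~\ref{lem:enhance} for it, that is, a monotone interpolation between consecutive complete graphs whose derivative controls the influence of a single step.

\end{document}
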